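\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\dd}{\,{\rm d}}

\title[A stable non-periodic ground state]
{Ergodic optimization on multidimensional full shifts:
a stable non-periodic ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a full shift over $\Z$, a typical Lipschitz function is maximized by a
periodic orbit. We show that this is false over $\Z^d$, for every $d\geq2$
and every alphabet with at least two symbols. We construct a locally
constant function whose unique maximizing measure is non-periodic and
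does not change under small Lipschitz perturbations. Equivalently, there
is a finite-range lattice gas whose non-periodic ground state is stable
against small many-body perturbations of all ranges at once. It satisfies
Mi\k{e}kisz's strict boundary condition for every pattern. We also
determine exactly which polynomial rates of decay of the perturbation are
compatible with such stability.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a finite alphabet, and let $\Z^d$ act on $\Omega=A^{\Z^d}$ by
the shifts $(\sigma^vx)_w=x_{v+w}$. Write $M(\Omega)$ for the set of
shift-invariant Borel probability measures. Given a continuous function
$f\colon\Omega\to\R$, a measure $\mu\in M(\Omega)$ is
{\it $f$-maximizing} if
\[\int f\dd\mu=\sup\left\{\int f\dd\nu\colon\nu\in M(\Omega)\right\}.\]
In statistical mechanics $-f$ is the energy per site, and $\mu$ is a
ground state. A configuration is {\it periodic} if its orbit is finite,
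and a measure is periodic if it is carried by one such orbit.

The typical periodic optimization (TPO) conjecture predicts that, for a
chaotic system, an open dense set of regular functions have a periodic
maximizing measure; see \cite{YH99,Jen19}. For $d=1$ and Lipschitz
functions, this is the content of Contreras' theorem \cite{Con16}. Huang,
Jenkinson, Xu and Zhang recently extended it to sofic shifts, and found
non-sofic shift spaces over $\Z$ on which it fails \cite{HJXZ1,HJXZ2}.

For $d\geq2$, single counterexamples are classical. Call a locally
constant function $H\colon\Omega\to\{0,1,2,\ldots\}$ a {\it penalty
function}, and put
\[X_H=\{x\in\Omega\colon H(\sigma^vx)=0\text{ for all }v\in\Z^d\}.\]
This is a shift of finite type. If it is non-empty, the
$(-H)$-maximizing measures are the invariant measures on $X_H$. Every
aperiodic tile set therefore gives a function with no periodic maximizing
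measure \cite{Rad85}. The question is whether this behavior can survive
all small perturbations of $H$.

For the best known tile set, Robinson's, the ground state does not
survive. This was observed by Mi\k{e}kisz and Radin \cite{MR86}, and
proved in the language of ergodic optimization by Gonschorowski, Quas and
Siefken \cite{GQS21}. Oguri and Shinoda \cite{OS} proved stability for
single-site fillable shifts, which however contain periodic
configurations. Mi\k{e}kisz \cite{Mie97,Mie99} showed that stability is
equivalent to a {\it strict boundary condition} on pattern counts. He
also constructed finite-range models whose non-periodic ground state
withstands small perturbations of two-body potentials. Kalugin and Katz
\cite{KK19} obtained related linear bounds on phason strain in terms of
the density of defects. To our knowledge, it has remained open whether a
finite-range model with a non-periodic ground state can be stable with
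respect to all patterns, and whether Contreras' theorem holds over
$\Z^d$. We settle both problems.

\subsection{Statements of the results}
Let $B_\rho=[-\rho,\rho]^d\cap\Z^d$. A function has {\it range} $\rho$
if it depends only on the coordinates in $B_\rho$. For a continuous
$g\colon\Omega\to\R$, put $\osc(g)=\max g-\min g$ and
\[\var_\rho(g)=\sup\{|g(x)-g(y)|\colon x=y\text{ on }B_\rho\},\]
and define the seminorm
\[[g]=\osc(g)+\sum_{\rho=0}^\infty(\rho+1)^{d-1}\var_\rho(g).\]
If $[g]<\infty$ and $x,y$ differ at finitely many sites, then the series
\[\Delta g(y|x)=\sum_{v\in\Z^d}\big(g(\sigma^vy)-g(\sigma^vx)\big)\]
converges absolutely. We call $x$ a {\it ground-state configuration} for
the energy $g$ if $\Delta g(y|x)\geq0$ for all such $y$.

\begin{thmA}
Let $d\geq2$ and $\#A\geq2$. There exist a penalty function $H$ and a
constant $C>0$ such that $X_H$ contains no periodic configuration and
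carries exactly one invariant measure $\mu$, and the following hold for
every continuous $g$ with $[g]<\infty$:
\begin{itemize}
\item[(a)] For every $\nu\in M(\Omega)$,
\[\left|\int g\dd\nu-\int g\dd\mu\right|\leq C[g]\int H\dd\nu.\]
\item[(b)] If $x\in X_H$ and $y\in\Omega$ differ at finitely many sites,
then
\[|\Delta g(y|x)|\leq C[g]\sum_{v\in\Z^d}H(\sigma^vy).\]
\end{itemize}
If $d=2$, no configuration in $X_H$ has a non-zero period. Moreover, for
$d=2$ and a suitable alphabet, $H$ can be taken to be a nearest-neighbor
interaction.
\end{thmA}

For $\theta\in(0,1)$, let ${\rm Lip}_\theta(\Omega)$ be the Banach space
of Lipschitz functions for the metric
$\theta^{\min\{|v|_\infty\colon x_v\neq y_v\}}$. Varying $\theta$ gives
all H\"older spaces.

\begin{thmB}
Let $H$, $C$, $\mu$ be as in Theorem~A.
\begin{itemize}
\item[(a)] If $[g]<1/C$, then $\mu$ is the unique $(-H+g)$-maximizing
measure, and every $x\in X_H$ is a ground-state configuration for the
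energy $H-g$.
\item[(b)] For every $\theta\in(0,1)$, the space
${\rm Lip}_\theta(\Omega)$ contains a non-empty open set of functions
with no periodic maximizing measure. Thus TPO fails on every full shift
over $\Z^d$ with $d\geq2$ and $\#A\geq2$.
\end{itemize}
\end{thmB}

Some decay of the perturbation is necessary. For $\alpha>0$ put
\[\|g\|_\alpha=\max|g|+\sup_{\rho\geq0}(\rho+1)^\alpha\var_\rho(g).\]

\begin{thmC}
\begin{itemize}
\item[(a)] If $\alpha>d$, the conclusion of Theorem~B(a) holds whenever
$\|g\|_\alpha$ is sufficiently small.
\item[(b)] Let $\alpha\leq d$, and let $H\not\equiv0$ be any penalty
function with $X_H\neq\emptyset$. There are locally constant functions
$g$, with $\|g\|_\alpha$ arbitrarily small, such that no
$(-H+g)$-maximizing measure is carried by $X_H$.
\end{itemize}
\end{thmC}

These results concern zero temperature. We make no claim that there are
non-periodic Gibbs states at positive temperature. For $d\geq3$, the
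configurations in our $X_H$ are constant in $d-2$ directions.

\subsection{Structure of the paper}
Our argument resembles a device of Shinoda, Takahasi and Yamamoto
\cite{STY}. They select words with nearly equal Birkhoff averages, keep
the good core of each word, and glue the cores into a subshift. A
Lipschitz penalty vanishing on that subshift then traps the maximizing
measures near a prescribed measure. We work over $\Z^d$, with
two further differences. The Birkhoff sums over the cores will be {\it exactly}
equal, for every locally constant function and at all large scales. And
the sites outside the cores will be paid for by the penalty. A
perturbation then gains nothing inside the cores, and gains less than it
pays outside them.

Blocks containing each smaller block equally often go back to
Grillenberger \cite{Gri73}. The difficulty is to force such blocks by
finitely many local rules, because the machinery that checks the rules
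has to be balanced too. We use the self-simulating tile sets of Durand,
Romashchenko and Shen \cite{DRS12}, which build on work of G\'acs
\cite{Gac01}. The addresses, the wires and the machine reading its own
program come from there. Durand and Romashchenko \cite{DR21} refined this
method to obtain minimal shifts, in which every admissible pattern occurs
in every large block. What we add is control of the {\it number} of
occurrences. It rests on a constant-weight encoding, a familiar tool in
circuit design, and on a layout that keeps the address apart from the
data.

The tile set is constructed in \S2. The only outside fact used is the
existence of a universal Turing machine with polynomial overhead.
Theorems~A and B are proved in \S3. Applications to lattice gases are
given in \S4, and Theorem~C is proved in \S5.

\section{Preliminaries}

In \S\ref{layouts} we introduce networks of local constraints. In
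\S\ref{balanced} we show that any such network can be rewritten in binary
so that the number of cells in each state is the same for all solutions.
In \S\ref{tiles} we construct the tile set. Throughout this section we
work in the plane, and intervals consist of integers.

\subsection{Layouts, labelings, solutions}\label{layouts}
Let $\Lambda$ be a finite set, and consider a square array of unit cells.
A {\it labeling} assigns an element of $\Lambda$ to every edge, including
the edges on the boundary. The {\it state} of a cell is the quadruple
$s=(s_W,s_E,s_S,s_N)\in\Lambda^4$ of labels on its west, east, south and
north edges. For a labeling $\ell$, we write $\ell_q$ for the state of
the cell $q$.

A {\it layout} over $\Lambda$ assigns to each cell a subset of
$\Lambda^4$, called its {\it type}. A labeling is a {\it solution} of the
layout if the state of every cell belongs to its type. A {\it wire} is a
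run of consecutive edges, crossed by one row or by one column, whose
labels are required to be equal. A horizontal and a vertical wire can
pass through the same cell without interacting.

\subsection{Balanced encoding}\label{balanced}

\begin{lemma}\label{gadget}
For every non-empty finite set $\Lambda$ there exist a power $K$ of $3$,
an injection $e\colon\Lambda\to\{0,1\}^K$, and $\{0,1\}$-labelings
$\varphi(s)$, $s\in\Lambda^4$, of the $K\times K$ square such that:
\begin{itemize}
\item[(a)] The words on the four sides of $\varphi(s)$ are $e(s_W)$,
$e(s_E)$, $e(s_S)$, $e(s_N)$.
\item[(b)] For each $u\in\{0,1\}^4$, the number of cells of $\varphi(s)$
in state $u$ does not depend on $s$.
\item[(c)] For each $R\subset\Lambda^4$ there is a layout $\Phi(R)$ over
$\{0,1\}$ whose solutions are exactly the labelings $\varphi(s)$,
$s\in R$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $J\geq(\#\Lambda)^4+4$ be a power of $3$, and put $K=3J$. Divide the
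square into nine $J\times J$ blocks. Number the rows and the columns of
each block from $1$ to $J$. Fix injections of $\Lambda^4$ and of
$\Lambda$ into $[4,J-1]$, both denoted by $\iota$.

We use eight families of wires, called buses. The {\it bottom bus} runs
through the three bottom blocks. It has one horizontal wire in row
$\iota(s)$ for each $s\in\Lambda^4$. The {\it top}, {\it left} and
{\it right buses} are defined in the same way. These four form the
{\it ring}, and their wires contain no edge on the boundary of the
square.

The {\it west bus} lies in the middle left block. It has one horizontal
wire in row $\iota(a)$ for each $a\in\Lambda$. Each of these wires
contains the edge on the boundary of the square, but not the edge shared
with the central block. The {\it east}, {\it south} and {\it north buses}
are defined in the same way. Thus exactly two buses cross in each of the
eight outer blocks.

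Define $\varphi(s)$ as follows. Give the label $1$ to the wire $\iota(s)$
in each bus of the ring. Give the label $1$ to the wires $\iota(s_W)$,
$\iota(s_E)$, $\iota(s_S)$, $\iota(s_N)$ of the west, east, south and
north bus respectively. Columns $2$ and $3$ of the bottom left block are
{\it test columns}. Among their horizontal edges interior to that block,
give the label $1$ to those above row $\iota(s)$ in column $2$, and to
those below row $\iota(s)$ in column $3$. All other edges get the label
$0$. Then (a) holds, where $e(a)$ has a single $1$, in position
$J+\iota(a)$.

In each outer block, exactly one horizontal and one vertical wire have
label $1$. Neither lies in the first or last row or column of the block,
or in a test column. So they cross in one cell, away from their ends, and
the number of cells in each state outside the test columns does not
depend on $s$. The two test columns together contain one cell in each of
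the states
\[(1,1,0,1),\quad(1,1,1,0),\quad(0,0,1,0),\quad(0,0,0,1),\]
and $J-3$ cells in state $(0,0,1,1)$. Their other cells have state
$(0,0,0,0)$. This proves (b).

Let the type of the cell $q$ in $\Phi(R)$ be
$\{\varphi(s)_q\colon s\in R\}$. Each $\varphi(s)$ with $s\in R$ is a
solution. Conversely, take any solution. Every relation among the edges
of one cell that holds in all $\varphi(s)$, $s\in R$, holds in this
solution. In particular, labels are constant along wires, and edges that
belong to no wire and to no test column have label $0$.

In rows $2,\ldots,J-1$ of a test column, the north label is the sum
modulo $2$ of the south and west labels. In column $2$, the lowest
interior edge has label $0$ and the highest has label $1$. Hence some
wire $\iota(s)$ of the bottom bus has label $1$, and necessarily
$s\in R$.

A ring wire with index $\iota(s)$ has label $1$ in $\varphi(s')$ only if
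$s'=s$. So when it has label $1$, every wire crossing it has the same
label as in $\varphi(s)$. Applying this to the bottom bus determines the
left, south and right buses. Applying it to the left and right buses
determines the bottom, top, west and east buses. The top bus then
determines the north bus. Finally, the test columns are determined by
their lowest edges and the rule modulo $2$. The solution is therefore
$\varphi(s)$, which proves (c).
\end{proof}

Given a layout $\lambda$ over $\Lambda$, replace each cell of type $R$ by
the square $\Phi(R)$, and call the result $\Phi(\lambda)$. Define
$\varphi(\ell)$ for a labeling $\ell$ in the same way. By
Lemma~\ref{gadget}(a)(c) and the injectivity of $e$, the map
$\ell\mapsto\varphi(\ell)$ is a bijection from the solutions of $\lambda$
to those of $\Phi(\lambda)$. Two sides carry the same word before this
replacement if and only if they do afterwards.

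\subsection{A self-similar tile set with equal counts}\label{tiles}
A {\it tile set} is a finite set $\tau$ with a horizontal and a vertical
compatibility relation. A pattern of tiles is {\it valid} if all adjacent
pairs are compatible. A valid pattern on $\Z^2$ is a {\it tiling}. A map
$S\colon\tau\to\tau^{[0,N)^2}$ acts on patterns by substitution.

\begin{prop}\label{key}
There exist an integer $N\geq3$, a non-empty tile set $\tau$, a map
$\tau\to(\Z/N\Z)^2$ called the address, and an injection
$S\colon\tau\to\tau^{[0,N)^2}$ such that:
\begin{itemize}
\item[(a)] In a valid pattern, the address increases by $e_1=(1,0)$ with
each step east, and by $e_2=(0,1)$ with each step north.
\item[(b)] The patterns $S(t)$ are exactly the valid patterns on
$[0,N)^2$ with address $0$ at the origin. A pattern $w$ is valid if and
only if $S(w)$ is valid.
\item[(c)] If $w$ is a valid pattern on $[-1,1]^2$, then the restriction
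of $S(w)$ to $[-1,N]^2$ depends only on $w_0$.
\item[(d)] For every $G\colon\tau\to\R$, the sum
$\sum_{q\in[0,N^2)^2}G(S^2(t)_q)$ does not depend on $t$.
\end{itemize}
\end{prop}

Part (c) says that $S$ forces the border, in the sense of Kellendonk
\cite{Kel95}. The new property is (d).

\begin{proof}
There are four steps. We fix the constants, describe a layout that
depends on a program, and choose the program so that the layout describes
itself. We then count tiles.
\medskip

\noindent{\it Step 1: The machine and the alphabets.}
Let $\mathcal R$ be the set of all subsets of $\{0,1\}^4$. Fix a one-tape
universal Turing machine $U$ with polynomial overhead
(see \cite[Chapter~1]{AB09}), normalized as follows. Let $\mathcal A$ be
any polynomial-time algorithm that maps a binary string and a ternary
string to an element of $\mathcal R$. Then there is a binary string $\pi$
such that $U$, started on the tape $\triangleright\,w\,\#\,\pi$, computes
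$\mathcal A(\pi,w)$ in time polynomial in $|w|$. The head starts on
$\triangleright$ and never moves to its left. It halts there, with the
answer recorded in its state.

Regard $U$ as a cellular automaton of radius one on a finite alphabet
$\mathcal Q$, which includes the head states. Halting configurations are
fixed by this automaton.

Let $\Lambda$ be a finite set containing $\{0,1,2\}$, $\{0,1\}^4$,
$\mathcal R$, $\mathcal Q$ and $\mathcal Q^2$. Apply Lemma~\ref{gadget}
to $\Lambda$ to get $K_1,\varphi_1,\Phi_1$, and to $\{0,1\}$ to get
$K_2,\varphi_2,\Phi_2$. None of these objects depends on the parameters
introduced next.
\medskip

\noindent{\it Step 2: The layout.}
Let $\pi$ be a binary string and $m$ a positive integer. Put
\[N=3^m,\quad n=\frac N{K_1K_2},\quad T=\frac n3,\quad r=2m,\quad
h=r+T.\]
We assume that
\begin{equation}\label{sizes}
T\text{ is an integer},\qquad r+2+|\pi|\leq T,\qquad h+17\leq n-3.
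\end{equation}
Identify $(\Z/N\Z)^2$ with $[0,N)^2$. The {\it digits} $p_1,\ldots,p_r$
of an address $p$ are the $m$ ternary digits of its first coordinate
followed by those of its second, least significant first.

We define a layout $\lambda=\lambda(\pi,m)$ over $\Lambda$ on the cells
$(a,b)\in[0,n)^2$, where $a$ is the column and $b$ is the row. Each
condition below involves the edges of a single cell, and the type of a
cell is the set of states satisfying all conditions on it. Edges that are
not mentioned must have label $0$.

\begin{itemize}
\item[(L1)] {\it The address.} For $1\leq k\leq r$, row $k$ and column
$k$ each carry a label in $\{0,1,2\}$ from one side of the square to the
opposite side. In the cell $(k,k)$ these two labels are equal. They are
copied from edge to edge, with two exceptions. The cells $(n-2,k)$,
$1\leq k\leq m$, add $1$ modulo $N$ to the number written in rows
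$1,\ldots,m$, passing the carry north. The cells $(k,n-2)$, $m<k\leq r$,
do the same to the number written in columns $m+1,\ldots,r$, passing the
carry east. Let $p$ be the address whose digits appear on the west side.

\item[(L2)] {\it The computation.} For $1\leq a,b\leq T$, the south edge
of the cell $(r+a,r+b)$ carries the symbol of $U$ at position $a$ and
time $b-1$. The edge between two horizontally adjacent such cells carries
the pair of their south labels. For $b<T$, the north label is given by
the local rule of $U$, a missing neighbor being read as blank.

The initial tape is $\triangleright\,p_1\cdots p_r\,\#\,\pi$, followed by
blanks. The digit $p_k$ is brought by a vertical wire that starts in the
cell $(r+1+k,k)$, where it must equal the label of row $k$. The other
initial symbols are prescribed. The south label of the cell $(r+1,h)$
must be a halting symbol, and its north label is the answer
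$R\in\mathcal R$.

\item[(L3)] {\it The data.} Four wires carry bits $u_W,u_E,u_S,u_N$
inward, from the two ends of row $h+17$ and the two ends of column $h+3$.
The west wire ends in the cell $(h+2,h+17)$, and the other three end in
the cell $(h+3,h+17)$. The edge between these two cells carries a
quadruple, and the two cells require it to be $u=(u_W,u_E,u_S,u_N)$. A
wire takes $u$ down column $h+2$, ending in row $h+1$.

\item[(L4)] {\it The comparison.} Enumerate $\{0,1\}^4$ as
$u^1,\ldots,u^{16}$. A wire takes $R$ up column $r+1$, ending in row
$h+16$. For $1\leq j\leq16$, the cell $(r+1,h+j)$ sends the bit
$\mathbf 1[u^j\in R]$ along a wire to the west edge of the
{\it comparison cell} $(h+1,h+j)$. The cell $(h+2,h+j)$ puts the bit
$\mathbf 1[u=u^j]$ on the east edge of the comparison cell. The
comparison cell allows only the pairs $(0,0)$, $(1,0)$, $(1,1)$ as its
west and east labels.
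\end{itemize}

All labels are determined by $p$ and $u$. A solution with given $(p,u)$
exists if and only if $U$ halts within $T-1$ steps with an answer $R$
that contains $u$. We denote it by $\ell(p,u)$. Its west, east, south and
north sides encode
\begin{equation}\label{sides}
(p,u_W),\quad(p+e_1,u_E),\quad(p,u_S),\quad(p+e_2,u_N)
\end{equation}
respectively, and opposite sides use the same positions.

We record two features of the layout.
\begin{itemize}
\item[(F1)] Every cell along the boundary of the square either has all
labels $0$ or is crossed by a single straight wire perpendicular to that
boundary. The four corner cells have all labels $0$.
\item[(F2)] Apart from the comparison cells, the state of each cell in
$\ell(p,u)$ is a function of $p$ alone, or a function of $u$ and one
digit $p_k$.
\end{itemize}
To see (F2), note that the wires in (L3) meet the labels in (L1) only in
the cells $(k,h+17)$ and $(h+3,k)$, $1\leq k\leq r$. These come before
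the counters, so the label met there is $p_k$. The wires in (L3) meet
neither the computation nor the wires that depend on $R$.
\medskip

\noindent{\it Step 3: Self-simulation.}
Put $\gamma_{\pi,m}=\Phi_2(\Phi_1(\lambda(\pi,m)))$. This is a layout
over $\{0,1\}$ on $[0,N)^2$, so $\gamma_{\pi,m}(q)\in\mathcal R$ for each
cell $q$.

The type of a cell of $\lambda(\pi,m)$ is found by a bounded number of
additions and comparisons of integers with $O(m)$ digits, and by reading
at most one symbol of $\pi$. The maps $\Phi_1$ and $\Phi_2$ are fixed
finite tables. Hence there is a polynomial-time algorithm $\mathcal A$
with
\[\mathcal A(\pi,q_1\cdots q_{2m})=\gamma_{\pi,m}(q)\]
whenever \eqref{sizes} holds. On other inputs let it return $\emptyset$.

Let $\pi$ be the string given by Step~1 for this algorithm. The number
$T$ grows exponentially in $m$. So we can fix $m$ such that \eqref{sizes}
holds and $U$ halts within $T-1$ steps on every tape
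$\triangleright\,w\,\#\,\pi$ with $|w|=2m$. Write
$\gamma=\gamma_{\pi,m}$. The answer $R$ in (L2) is now $\gamma(p)$. Thus
the solutions of $\lambda$ are exactly the labelings $\ell(t)$ with $t$
in
\[\tau=\{(p,u)\colon p\in(\Z/N\Z)^2,\ u\in\gamma(p)\}.\]
This set is non-empty, because the corner cells of $\lambda$ have
non-empty type.

The address of $(p,u)$ is $p$. Declare that $(p',u')$ may lie east of
$(p,u)$ if $p'=p+e_1$ and $u'_W=u_E$. Declare that it may lie north of
$(p,u)$ if $p'=p+e_2$ and $u'_S=u_N$. Then (a) holds. For $t\in\tau$ and
$q\in[0,N)^2$, define
\[S(t)_q=(q,u_q(t)),\qquad u_q(t)=\varphi_2(\varphi_1(\ell(t)))_q.\]

A valid pattern on $[0,N)^2$ with address $0$ at the origin is the same
thing as a solution of $\gamma$. By \S\ref{balanced}, these solutions
correspond bijectively to those of $\lambda$. So $S$ is injective and has
the image described in (b). By \eqref{sides}, the squares $S(t)$ and
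$S(t')$ match along a side if and only if $t$ and $t'$ are compatible.
This proves (b).

Let $t'$ be a neighbor of $t$ in a valid pattern. By (F1), the cells of
$\ell(t')$ along the common side are determined by the word on that side,
and hence by $t$. The corner cells of every $\ell(t')$ are the same.
Applying $\varphi_1$ and $\varphi_2$ gives (c).
\medskip

\noindent{\it Step 4: Counting tiles.}
For $G\colon\tau\to\R$, put $(\mathcal SG)(t)=\sum_qG(S(t)_q)$. The sum
in (d) is $(\mathcal S^2G)(t)$. We first claim that there are functions
$G_0,\ldots,G_r$ such that
\begin{equation}\label{split}
(\mathcal SG)(p,u)=G_0(p)+\sum_{k=1}^rG_k(p_k,u)
\quad\text{for all }(p,u)\in\tau.
\end{equation}
Group the terms of $(\mathcal SG)(p,u)$ according to the cell of
$\lambda$ from which they come. Each group is a function of the state of
that cell in $\ell(p,u)$. By (F2), it has the required form unless the
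cell is a comparison cell. Any function $f$ on $\{(0,0),(1,0),(1,1)\}$
satisfies
\[f(\xi,\eta)=f(0,0)+\big(f(1,0)-f(0,0)\big)\xi
+\big(f(1,1)-f(1,0)\big)\eta.\]
In a comparison cell, $\xi$ depends only on $p$ and $\eta$ only on $u$.
This proves \eqref{split}. Extend each $G_k$, $k\geq1$, arbitrarily to
$\{0,1,2\}\times\{0,1\}^4$.

By \eqref{split},
\[(\mathcal S^2G)(t)=\sum_qG_0(q)+\sum_{k=1}^r\sum_qG_k(q_k,u_q(t)),\]
where $q_k$ is the $k$-th digit of $q$. The first sum does not involve
$t$. Fix $k\geq1$, and write $q=K_1K_2\,a+K_2\,b+c$ with
$a\in[0,n)^2$, $b\in[0,K_1)^2$ and $c\in[0,K_2)^2$. Then
\[u_q(t)=\varphi_2\big(\varphi_1(\ell(t)_a)_b\big)_c.\]
Since $K_1$ and $K_2$ are powers of $3$, the digit $q_k$ is a function of
$(a,b)$ or a function of $c$.

In the first case, fix $(a,b)$ and sum over $c$. The result does not
depend on $t$, by Lemma~\ref{gadget}(b) for $\varphi_2$. In the second
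case, fix $(a,c)$ and sum over $b$. We are then summing the fixed
function $u\mapsto G_k(q_k,\varphi_2(u)_c)$ over the states of the cells
of $\varphi_1(\ell(t)_a)$. The result does not depend on $t$, by
Lemma~\ref{gadget}(b) for $\varphi_1$. This proves (d).
\end{proof}

\section{On the proofs of Theorems A and B}

We define the penalty function in \S\ref{penalty}. In \S\ref{cores} we
split an arbitrary configuration into cores and a remainder. The two
theorems are deduced in \S\ref{pfA} and \S\ref{pfB}.

\subsection{The penalty function}\label{penalty}
Let $\tau$, $N$, $S$ be as in Proposition~\ref{key}. The patterns
$S^k(t)$ are valid, so tilings exist by compactness. By
Proposition~\ref{key}(a)(b), every tiling is a translate of $S(z)$ for a
tiling $z$. A period of $S(z)$ lies in $N\Z^2$, and dividing it by $N$
gives a period of $z$. By iteration, no tiling has a non-zero period.

We treat two cases together. In each, a tile $t$ is represented by a
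{\it code block} $\kappa(t)\in A^{[0,M)^2}$.
\medskip

\noindent{\it Case 1: $d=2$ and $A=\tau$.} Let $M=1$ and let $\kappa$ be
the identity. Let $H(y)$ be the number of incompatible pairs among
$(y_0,y_{e_1})$ and $(y_0,y_{e_2})$.
\medskip

\noindent{\it Case 2: $d\geq2$ and $A\supset\{0,1\}$.} Identify $\tau$
with $\{1,\ldots,\#\tau\}$, and put $M=\#\tau+5$. Let $\kappa(t)$ equal
$1$ on the {\it marker} $\{0,1\}^2$ and at the site $(t+2,3)$, and $0$
elsewhere. In any array of code blocks, the $2\times2$ squares of $1$'s
are exactly the markers.

Call a pattern {\it flat} if it does not depend on the last $d-2$
coordinates. Let $X$ be the set of flat configurations that are, in the
first two coordinates, translates of $\kappa(z)$ for a tiling $z$. Put
$H(y)=0$ if $y|_{B_{2M}}$ occurs in $X$, and $H(y)=1$ otherwise.
\medskip

In both cases we have the following property.
\begin{itemize}
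\item[($*$)] If $H(\sigma^vy)=0$ for all $v\in B_\rho$, then
$y|_{B_\rho}$ is flat, and it is the restriction of a translate of
$\kappa(z)$ for a valid rectangular pattern $z$.
\end{itemize}
This is clear in Case~1. In Case~2, each window $v+B_{2M}$ with
$v\in B_\rho$ is flat and has a grid of code blocks. The windows at
adjacent sites share a marker, so their grids agree. Every block that
meets $B_\rho$ lies in one window together with its neighbors. Hence it
is a code block and is compatible with them, which gives ($*$).

It follows that $X_H$ is the set of tilings in Case~1, and that $X_H=X$
in Case~2. So $X_H$ is non-empty. The first two coordinates of a period
of a point of $X_H$ form $M$ times a period of a tiling, and therefore
vanish. This proves the assertions of Theorem~A about periods.

\subsection{Cores}\label{cores}
Fix $k\geq0$, and put $L=MN^{k+3}$ and
\[D=[0,L)^2\times\{0\}^{d-2},\qquad
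D^+=[-L,2L)^2\times[-L,L]^{d-2}.\]
Call $v\in\Z^d$ an {\it anchor} of $y\in\Omega$ if $(\sigma^vy)|_{D^+}$
is flat and equals $\kappa(S^{k+3}(w))$ for a valid pattern $w$ on
$[-1,1]^2$. In this case we call $v+D$ a {\it core} of $y$.

\begin{lemma}\label{core-lem}
\begin{itemize}
\item[(a)] Distinct cores of a configuration are disjoint.
\item[(b)] If $H(\sigma^vy)=0$ for all $v\in B_{3L}$, then the origin
lies in a core of $y$.
\item[(c)] For every function $g$ of range $\rho\leq N^k$, there is a
number $\bar g\in[\min g,\max g]$ such that
\[\sum_{v\in F}\big(g(\sigma^vy)-\bar g\big)=0\]
for every $y\in\Omega$ and every core $F$ of $y$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose that two cores share a site. Then they lie in the same plane.
In Case~2 their enlargements by $D^+$ share a marker, so their grids of
code blocks agree. The code block containing the common site thus
represents the same tile in both cores. The address of this tile locates
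the square $S(t)$ that contains it. This square is therefore common to
both cores, and so is $t$, since $S$ is injective. The address of $t$
locates the next square. After $k+3$ such steps we find that the two
cores coincide.

(b) By ($*$), the configuration is flat on $B_{3L}$ and represents a
valid pattern on the square of radius $3N^{k+3}$ about the tile at the
origin. By Proposition~\ref{key}(a)(b), a valid pattern on a square of
radius $\rho$ contains the $S$-image of a valid pattern on a square of
radius $\rho/N-1$, whose central block contains the origin. After $k+3$
steps, the radius is at least $3-\sum_{j\geq0}N^{-j}\geq1$. This gives
the required pattern $w$.

(c) Let $w'$ be a valid pattern on $[-1,1]^2$ with center $t$. By
Proposition~\ref{key}(c), the restriction of $\kappa(S^{k+1}(w'))$ to the
$MN^k$-neighborhood of its central block depends only on $t$. Extend this
pattern flatly. As $\rho\leq MN^k$, the sum of $g\circ\sigma^v$ over the
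sites $v$ of the central block, in one plane, is a number $G(t)$
depending only on $t$. Put $G(t)=0$ if $t$ is the center of no such
pattern.

Let $F$ be a core, given by a pattern $w$. It consists of $N^4$ blocks of
side $MN^{k+1}$, indexed by the tiles of $S^2(w_0)$. Each of these tiles
is the center of a valid $3\times3$ subpattern of $S^2(w)$. Therefore
\[\sum_{v\in F}g(\sigma^vy)=\sum_qG(S^2(w_0)_q).\]
By Proposition~\ref{key}(d), this number is the same for all cores. Let
$\bar g$ be its quotient by $L^2$. Cores exist by (b), so $\bar g$ is an
average of values of $g$.
\end{proof}

\subsection{Proof of Theorem A}\label{pfA}
Suppose first that $g$ has range $\rho$. Let $k\geq0$ be minimal with
$N^k\geq\rho+1$, and use the cores of \S\ref{cores} for this $k$. With
$C_0=(7MN^4)^d$, we have
\begin{equation}\label{volume}
\#B_{3L}=(6L+1)^d\leq C_0(\rho+1)^d.
\end{equation}

Let $\nu\in M(\Omega)$, and let $E$ be the clopen set of configurations
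with an anchor at the origin. The sets $\sigma^vE$, $v\in D$, are
disjoint by Lemma~\ref{core-lem}(a). Their union $E'$ consists of the
configurations for which the origin lies in a core. By invariance and
Lemma~\ref{core-lem}(c),
\[\int_{E'}(g-\bar g)\dd\nu
=\int_E\sum_{v\in D}(g\circ\sigma^v-\bar g)\dd\nu=0.\]
By Lemma~\ref{core-lem}(b), we have
$\nu(\Omega\setminus E')\leq\#B_{3L}\int H\dd\nu$. Since
$|g-\bar g|\leq\osc(g)$, we obtain from \eqref{volume} that
\begin{equation}\label{local-a}
\left|\int g\dd\nu-\bar g\right|
\leq C_0(\rho+1)^d\osc(g)\int H\dd\nu.
\end{equation}
In particular, every invariant measure on $X_H$ gives $g$ the integral
$\bar g$. Hence $X_H$ carries exactly one invariant measure $\mu$, and
$\bar g=\int g\dd\mu$.

Next, let $x\in X_H$, and let $y$ differ from $x$ on a finite set $Y$. By
Lemma~\ref{core-lem}(a)(b), the cores of $x$ partition $\Z^d$. Choose a
finite union $V$ of them that contains $Y+B_{3L}$. If a core of $y$ meets
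the complement of $V$, then its enlargement by $D^+$ avoids $Y$. It is
then a core of $x$, and so it is disjoint from $V$. Thus every core of
$y$ lies inside $V$ or outside $V$. Also $g(\sigma^vy)=g(\sigma^vx)$ for
$v\notin V$.

Let $V'$ be the set of sites of $V$ that lie in no core of $y$. Applying
Lemma~\ref{core-lem}(c) to both $x$ and $y$ gives
\[\Delta g(y|x)=\sum_{v\in V'}\big(g(\sigma^vy)-\bar g\big).\]
By Lemma~\ref{core-lem}(b), we have
$\#V'\leq\#B_{3L}\sum_vH(\sigma^vy)$. Therefore
\begin{equation}\label{local-b}
|\Delta g(y|x)|\leq C_0(\rho+1)^d\osc(g)\sum_vH(\sigma^vy).
\end{equation}

Now let $g$ be continuous with $[g]<\infty$. Fix a symbol of $A$. Let
$g^{(j)}(y)$ be the value of $g$ at the configuration that equals $y$ on
$B_{2^j-1}$ and equals the fixed symbol elsewhere. Put $g_0=g^{(0)}$, and
$g_j=g^{(j)}-g^{(j-1)}$ for $j\geq1$. Then $g=\sum_jg_j$ uniformly, and
$g_j$ has range $2^j-1$. Moreover $\osc(g_0)\leq\osc(g)$, and
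$\osc(g_j)\leq2\var_{2^{j-1}-1}(g)$ for $j\geq1$. For $j\geq2$,
monotonicity of $\var_\rho(g)$ in $\rho$ gives
\[2^{jd}\var_{2^{j-1}-1}(g)\leq
4^d\sum_{\rho=2^{j-2}}^{2^{j-1}-1}(\rho+1)^{d-1}\var_\rho(g).\]
Consequently
\[\sum_{j\geq0}2^{jd}\osc(g_j)\leq2\cdot4^d[g].\]

Put $C=2\cdot4^dC_0$. Summing \eqref{local-a} over the functions $g_j$
gives (a). Since $\var_\rho(g^{(j)})\leq\var_\rho(g)$ for all $j$ and
$\rho$, dominated convergence gives
$\Delta g^{(j)}(y|x)\to\Delta g(y|x)$. So summing \eqref{local-b} gives
(b). Case~2 covers every $d\geq2$ and every alphabet, and Case~1 gives
the nearest-neighbor model.\qed

\subsection{Proof of Theorem B}\label{pfB}
Let $[g]<1/C$. By Theorem~A(a), every $\nu\in M(\Omega)$ satisfies
\begin{equation}\label{gap}
\int(-H+g)\dd\nu\leq\int(-H+g)\dd\mu-(1-C[g])\int H\dd\nu.
\end{equation}
If $\nu\neq\mu$, then $\nu$ is not carried by $X_H$, and so
$\int H\dd\nu>0$. Hence $\mu$ is the unique maximizing measure. If
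$x\in X_H$ and $y$ differs from $x$ at finitely many sites, then
Theorem~A(b) gives
\[\Delta(H-g)(y|x)\geq(1-C[g])\sum_vH(\sigma^vy)\geq0.\]
This proves (a).

If $g\in{\rm Lip}_\theta(\Omega)$ has Lipschitz constant $c$, then
$\osc(g)\leq c$ and $\var_\rho(g)\leq c\,\theta^{\rho+1}$. So $[g]$ is
bounded by a constant multiple of $c$, and (a) applies on a ball about
$-H$ in ${\rm Lip}_\theta(\Omega)$. The measure $\mu$ is not periodic,
since $X_H$ contains no periodic configuration. This proves (b).\qed

\section{Applications}

In this section $H$, $C$ and $\mu$ are as in Theorem~A.

\subsection{Strict boundary conditions}
Let $g$ be the indicator function of a pattern on $B_\rho$. Then
$\Delta g(y|x)$ is the change in the number of occurrences of the pattern
under a local excitation $y$ of $x\in X_H$. By \eqref{local-b}, this
change is at most $C_0(\rho+1)^d$ times the energy of the excitation.
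This is the strict boundary condition for local excitations of
\cite{Mie97,Mie99}, and it holds for every pattern.

The corresponding bound on fluctuations also holds. Let $x\in X_H$ and
let $V\subset\Z^d$ be finite. The cores of $x$ contained in $V$
contribute nothing to
\[\sum_{v\in V}\Big(g(\sigma^vx)-\int g\dd\mu\Big).\]
Every other site of $V$ is within distance $L$ of the complement of $V$.
So this sum is bounded by a constant, depending only on $\rho$, times the
size of the boundary of $V$.

\subsection{Many-body interactions}
Let $(\Psi_F)$ be a translation-invariant interaction, indexed by the
non-empty finite sets $F\subset\Z^d$. Its energy per site is
$\sum_{F\ni0}\Psi_F/\#F$. The seminorm $[\,\cdot\,]$ of this function is
at most a constant times
\[\sum_{F\ni0}\frac{(\operatorname{diam}F+1)^d}{\#F}\max|\Psi_F|.\]
If this quantity is small, then by Theorem~B adding $\Psi$ to $H$ leaves
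$\mu$ as the unique invariant ground state. No restriction is placed on
the range of $\Psi$ or on the number of interacting particles.

\subsection{Zero temperature limit}
Let $[g]<1/C$, and let $\nu_\beta$ be any equilibrium state for the
potential $\beta(-H+g)$, $\beta>0$. Entropy takes values in
$[0,\log\#A]$. Comparing $\nu_\beta$ with $\mu$ in the variational
principle and using \eqref{gap}, we get
\[\int H\dd\nu_\beta\leq\frac{\log\#A}{\beta(1-C[g])}.\]
By Theorem~A(a), it follows that
$\int f\dd\nu_\beta=\int f\dd\mu+O([f]/\beta)$ whenever $[f]<\infty$.
Thus an open set of interactions have the same non-periodic limit at zero
temperature.

\section{Slowly decaying perturbations}

We finish with the proof of Theorem~C. If $\alpha>d$, then
$\sum_\rho(\rho+1)^{d-1-\alpha}$ converges. So $[g]$ is bounded by a
constant multiple of $\|g\|_\alpha$, and (a) follows from Theorem~B.

For (b), let $H$ have range $\rho_0$. The idea is to reward one defect at
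many scales. For $j\geq1$, let $\chi_j(y)=1$ if $H(\sigma^vy)>0$ for some
$v\in B_{2^j}$, and let $\chi_j(y)=0$ otherwise. For $\varepsilon>0$ and
$m\geq1$, put
\[g=\varepsilon\sum_{j=1}^m2^{-jd}\chi_j.\]
Since $\chi_j$ has range $2^j+\rho_0$, we have
\[\var_\rho(g)\leq\varepsilon\sum_{j\geq1,\ 2^j>\rho-\rho_0}2^{-jd}.\]
Hence $\|g\|_\alpha\leq\|g\|_d\leq C_1\varepsilon$, where $C_1$ depends
only on $d$ and $\rho_0$. The function $-H+g$ vanishes on $X_H$. It
therefore suffices to find, for each $\varepsilon$, an integer $m$ and an
invariant measure that gives $-H+g$ a positive integral.

Choose a pattern on $B_{\rho_0}$ on which $H$ is positive, a
configuration $x\in X_H$, and an integer $P>2^{m+1}+4\rho_0+1$. Overwrite
$x$ with the chosen pattern on $Pw+B_{\rho_0}$ for every $w\in\Z^d$, and
call the result $y$. Let $\nu$ be a limit point of the averages of the
point masses at $\sigma^vy$ over growing boxes. Then $\nu\in M(\Omega)$,
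and
\[\int H\dd\nu\leq P^{-d}(4\rho_0+1)^d\max H,\qquad
\int\chi_j\dd\nu\geq P^{-d}2^{jd}\quad(1\leq j\leq m).\]
Consequently
\[\int(-H+g)\dd\nu\geq
P^{-d}\big(\varepsilon m-(4\rho_0+1)^d\max H\big),\]
which is positive for large $m$. This proves Theorem~C.\qed

\end{document}
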